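\documentclass[12pt]{amsproc}
\usepackage{amssymb,amsmath,geometry}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\lea}{\lessapprox}
\newcommand{\gea}{\gtrapprox}

\begin{document}
\title{On the sharp Nikodym maximal inequality for generic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{42B25}
\keywords{Nikodym maximal function, chaotic curvature, generic metrics.}

\begin{abstract}
We prove the $L^{7/3}$ bound for the Nikodym maximal function on 3-manifolds with chaotic curvature, which Sogge left open in 1999. The proof needs only a weaker curvature condition, which a generic metric satisfies in all directions. We deduce that, for an open dense set of metrics on any closed 3-manifold, the Euclidean $L^p$ bounds hold exactly when $p\le7/3$. The main step is to locate almost totally geodesic surfaces and to apply inside them a 2-dimensional $L^2$ estimate for an auxiliary maximal function.
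\end{abstract}
\maketitle

\section{Introduction}

In this paper we find the exact range of $p$ for which the Nikodym maximal function of a generic 3-manifold obeys the Euclidean $L^p$ bound. One step of our proof is a local form of an idea that Sogge \cite{sogge} and Xi \cite{xi} used in constant curvature: the tubes crossing a fixed tube are controlled by an auxiliary maximal function, whose $L^2$ norm can be estimated on totally geodesic surfaces. A generic metric has no such surfaces. We show that a badly overlapping family of tubes produces approximate ones, and that curvature limits how good the approximation can be.

Let $(M^3,g)$ be smooth and closed, and fix $\ell>0$ less than half the injectivity radius. Let $\V=-\V$ be a closed set of unit tangent vectors. A geodesic segment $\gamma$ of length $\ell$ is \emph{admissible} if its unit tangents belong to $\V$. Writing $T^\delta_\gamma$ for its $\delta$-neighborhood, set
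\[f^{**}_\delta(x)=\sup_{\gamma\ni x,\ \gamma\ \mathrm{admissible}}\frac1{|T^\delta_\gamma|}\int_{T^\delta_\gamma}|f|.\]
The usual Nikodym maximal function is the case where $\V$ contains all unit vectors. The question is for which $p$ one has
\begin{equation}\label{main}
\|f_\delta^{**}\|_{L^p(M^3)}\le C_\epsilon\delta^{1-\frac3p-\epsilon}\|f\|_{L^p(M^3)}\qquad\text{for all }\epsilon>0.
\end{equation}
The power of $\delta$ is the one dictated by the characteristic function of a $\delta$-ball.

In $\R^3$, Bourgain \cite{bourgain} reached $p=7/3$ and Wolff \cite{wolff} reached $p=5/2$. Sogge \cite{sogge} extended Wolff's bound to constant curvature, and Xi \cite{xi} did so in all dimensions. Gao, Liu and Xi \cite{gaolx} later showed that the constant curvature problem is equivalent to the Euclidean one. Wang and Zahl \cite{wz} proved the Kakeya set conjecture in $\R^3$, and a proof of the maximal conjecture there appears in the preprint \cite{openai}. We use neither result.

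Variable curvature is different. Minicozzi and Sogge \cite{ms} showed that \eqref{main} always holds for $p\le2$, and may fail for every $p>2$. To exclude their examples, Sogge introduced the \emph{chaotic curvature condition}:
\begin{equation}\label{chaos}
|\Ric(n,w)|+|(\nabla_v\Ric)(n,w)|\ne0\quad\text{for all orthonormal }v,w,n\text{ with }v\in\V.
\end{equation}

\begin{theorem}[C. Sogge, 1999]\label{thmS}
Under \eqref{chaos}, Nikodym-type sets formed from admissible geodesics have Minkowski dimension at least $7/3$.
\end{theorem}

Sogge showed that $p=7/3$ is the most one can hope for in \eqref{main} under this condition, and he left that estimate open, pointing to the difficulty of small scales, where the geometry becomes Euclidean. (His result is called an $L^{7/3}$ bound in \cite{sxx}, but see the abstract and introduction of \cite{sogge}.) More recently, building on \cite{dggz}, Guo, Liu and Xi \cite{glx} used the polynomial method to prove maximal estimates that give Hausdorff dimension $2+\frac17$ under \eqref{chaos}. Dai, Gong and Guo \cite{dgg} found that \eqref{chaos} cannot hold in all directions at once, and obtained dimension $2+\frac1{11}$ for generic analytic metrics. Nadjimzadah \cite{nad} obtained dimension $2.348\ldots$ for an open class of translation-invariant indefinite phases. That class does not contain Riemannian distance functions, and the estimate involves an unspecified power of the density, so it is not a maximal inequality at that exponent.

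For a unit vector $n$, put
\[D(n)=\max_{w}|\Ric(n,w)|+\max_{v,w}|(\nabla_v\Ric)(n,w)|,\]
where $v,w$ range over all unit vectors orthogonal to $n$. By the Codazzi equation, $D$ vanishes on the normals of a totally geodesic surface.

\begin{theorem}\label{thmA}
Suppose that $D(n)>0$ whenever $n$ is orthogonal to some $v\in\V$. Then \eqref{main} holds for $1\le p\le7/3$. In particular, this is so under \eqref{chaos}.
\end{theorem}

\begin{theorem}\label{thmB}
On every closed 3-manifold there is a $C^\infty$ open and dense set of metrics for which, with no restriction on directions, \eqref{main} holds if and only if $1\le p\le7/3$.
\end{theorem}

Here is the plan of the proof. We localize to geodesic arcs of length $r$ that meet at angle $\theta$. Trilinear Kakeya attaches a plane to each point of high multiplicity. If these planes twist along the geodesics, a bush argument gives the exponent $7/3$. If they do not, the geodesics fall into thin neighborhoods of almost totally geodesic surfaces. The auxiliary maximal function lets us magnify such a neighborhood with almost no loss, and we start again. Curvature stops the process at relative thickness $r^3\theta^2$, which is exactly what the exponent $7/3$ allows.

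Several other ingredients are borrowed. The two-ends reduction is Wolff's \cite{wolff}. Planes and grains go back to Katz, {\L}aba and Tao \cite{klt}, and their link with multilinear estimates to Bennett, Carbery and Tao \cite{bct}. Our bush argument is related to those of Bourgain \cite{bourgain} and Schlag \cite{schlag}. Rescaling of slabs is used in \cite{wz}, and twisting of grains in \cite{kwz,nad}. The weighted form of our $L^2$ estimate combines the arguments of C\'ordoba \cite{cordoba} and Kaufman \cite{kaufman}, and the choice of its scale is in the spirit of Keleti and Shmerkin \cite{ks}.

We prove Theorem \ref{thmA} in Section 2 and Theorem \ref{thmB} in Section 3.

\section{Nikodym maximal function in spaces of nondegenerate curvature}

By interpolation with the trivial $L^1$ bound, we need only treat $p=7/3$. Fix $0<\epsilon<1/10$. Let $\delta$ be a small dyadic number, let $\kappa$ be the dyadic number in $(\delta^\epsilon/2,\delta^\epsilon]$, and put $L=\log(1/\delta)$. We write $A\lea B$ or $A=O^*(B)$ if $|A|\le L^CB$ with $C$ independent of $\delta$, and $A\approx B$ if $A\lea B\lea A$. All polynomials have degree bounded independently of $\delta$, and $\|P\|$ is the size of the largest coefficient of $P$. In each lemma, the constants and degrees in the conclusion may depend on those in the hypothesis. This is harmless, since each lemma is used $O_\epsilon(1)$ times.

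\subsection{Preliminaries}

We may assume that $f$ is supported in a small coordinate ball, with coordinates $(x_0,x)\in\R\times\R^2$. On each dyadic $\delta$-cube let $\tilde f$ be the mean of $|f|$ over a large fixed dilate of the cube. Then $\|\tilde f\|_p\lesssim\|f\|_p$, and the mean of $|f|$ over $T^\delta_\gamma$ is $\lesssim\int_\gamma\tilde f$. Values below $\delta^{10}\max\tilde f$ are negligible. Splitting the rest into $O(L)$ level sets, we may replace $\tilde f$ by $\chi_E$, where $E$ is a union of dyadic $\delta$-cubes. After separating three cases and permuting coordinates, each segment crosses the ball along a geodesic graph $x=x_\gamma(x_0)$ of bounded slope.

Let $Y_\gamma^0$ be the set of $x_0$ at which the segment $\gamma$ lies in $E$. Given $\lambda_0\ge\delta$, take a maximal $\delta$-separated set of points lying on admissible segments with $|Y^0_\gamma|\ge\lambda_0$, and choose one such segment for each point. We obtain a finite family $\Gamma_0$, counted with repetitions, and $\delta$-separated points $p_\gamma\in\gamma$. It suffices to show
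\begin{equation}\label{goal}
|E|\gea\kappa^{14}\lambda_0^{7/3}\delta^{2/3}\cdot\delta^3\#\Gamma_0.
\end{equation}
Indeed, we can then sum over dyadic $\lambda_0$. The levels below $\delta$ contribute $\lesssim\delta^{7/3}\le\delta^{-2/3}|E|$ to the $p$-th power of the norm.

A \emph{frame} is a system of coordinates $(t,y,z)$, $0\le t\le1$, given by
\[x_0=\bar x_0+rt,\qquad x=x_{\bar\gamma}(x_0)+r\theta\,\Theta X,\qquad X=(y,\,h(t,y)+\alpha z).\]
Here $\bar\gamma\in\Gamma_0$, $\Theta$ is a rotation, $h$ is a polynomial with $\|h\|\lea1$, and $r\le\kappa^2$ and $\theta,\alpha\le1$ are dyadic. We put
\[\Delta=\frac{\delta}{r\theta\alpha},\qquad K=\alpha+r,\]
and require $\Delta\le\kappa$. In particular $r,\theta,\alpha\ge\delta$. In a frame we write geodesics as $\gamma(t)=(y(t),z(t))$. We give each member of $\Gamma_0$ the mass $\theta^{-2}\delta^3$, call this measure $\mu$, and put $\nu=\mu\times dt$.

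Let $\emptyset\neq\Gamma\subset\Gamma_0$ and let $I\subset\Gamma\times[0,1]$ be measurable. Elements of $I$ are \emph{incidences}, and $I_\gamma=\{t:(\gamma,t)\in I\}$. A \emph{cell} is a set $\{t\}\times q$ with $q$ a dyadic $\Delta$-square. Put
\[\Gamma(t,q)=\{\gamma:(\gamma,t)\in I,\ \gamma(t)\in q\},\]
and let $E(I)$ be the union of the \emph{occupied} cells, those with $\Gamma(t,q)\ne\emptyset$. For $\lambda\ge\delta^2$ and $N>0$, we call $(\Gamma,I)$ a \emph{$(\lambda,N)$-configuration} if:
\begin{itemize}
\item[(C1)] each $\gamma\in\Gamma$ satisfies $|\gamma|+|\gamma'|\lea1$ on $[0,1]$, and its unit tangent lies in $\V$ at some time in $[0,1]$;
\item[(C2)] $|I_\gamma\cap J|\lea\lambda|J|^\epsilon$ for all $\gamma$ and all intervals $J$ with $|J|\ge\kappa$;
\item[(C3)] $\mu\{\gamma\in\Gamma(t,q):y'(t)\in U\}\lea N\Delta^2|U|^\epsilon$ for all cells and all intervals $U$ with $|U|\ge\kappa$;
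\item[(C4)] $\nu(I)\gea\lambda\mu(\Gamma)+N|E(I)|$.
\end{itemize}
These imply $\lambda\lea1$ and $\nu(I)\approx\lambda\mu(\Gamma)\approx N|E(I)|$. A configuration is \emph{regular} if $|I_\gamma|\approx\lambda$ for all $\gamma\in\Gamma$ and $\mu(\Gamma(t,q))\approx N\Delta^2$ for all occupied cells.

\begin{lemma}\label{refine}
Let $(\Gamma,I)$ be a $(\lambda,N)$-configuration.

$\mathrm{(a)}$ Every $I'\subset I$ with $\nu(I')\gea\nu(I)$ contains a regular $(\lambda,N)$-configuration of measure at least $\nu(I')/2$.

$\mathrm{(b)}$ Suppose $I$ is partitioned so that each curve and each cell occurs in $\lea1$ parts. Then some part, with the curves occurring in it, is a $(\lambda,N)$-configuration.
\end{lemma}

\begin{proof}
Conditions (C1)--(C3) pass to subsets. For (a), delete from $I'$ every curve with $|I'_\gamma|<L^{-C}\lambda$ and every cell of mass less than $L^{-C}N\Delta^2$. Repeat countably often and take the intersection. Each curve or cell is deleted at most once, so the total loss is at most $L^{-C}(\lambda\mu(\Gamma)+N|E(I)|)\le\nu(I')/2$ for large $C$. The survivors obey both lower bounds. For (b), the right sides of (C4) for the parts add up to $\lea\nu(I)$, so (C4) holds for one part.
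\end{proof}

For a regular configuration, (C2) and (C3) provide $\eta\approx1$ such that an interval of length $2\eta$ contains at most a tenth of any $I_\gamma$, and at most a tenth of the slopes $y'(t)$ in any cell. For the same reason, any fixed proportion of these times or slopes contains as many $\approx1$-separated points as we need for Lagrange interpolation.

Next we compute the geodesic equation in a frame. Call a smooth function \emph{tame} if it and each of its derivatives are $\lea1$ wherever $t\in[0,1]$ and the other variables are $\lea1$. In any coordinates, geodesic graphs solve
\begin{equation}\label{spray}
x_k''=-\mathsf C^k(V,V)+x_k'\,\mathsf C^0(V,V),\qquad V=(1,x'),
\end{equation}
where $\mathsf C^k$ are the Christoffel forms. Subtracting the equation for $\bar\gamma$ gives $X''=rH(rt,rX,X')$, where $H$ is smooth uniformly in $r,\theta$ and is a cubic polynomial in $X'$. Substitute $X=(y,h+\alpha z)$. Since $z,z'$ enter $H$ only through $\alpha z,\alpha z'$, we get
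\begin{equation}\label{ode}
y''=rR_1(t,\gamma,\gamma'),\qquad z''=G(t,y,y')+rR_2(t,\gamma,\gamma'),
\end{equation}
\begin{equation}\label{defect}
\alpha G(t,y,u)=-\mathcal Dh+rR_3(t,y,u),\qquad\mathcal Dh:=h_{tt}+2uh_{ty}+u^2h_{yy}.
\end{equation}
Here the $R_i$ are tame and $G$ is the value of $z''$ when $z=z'=0$. Applying \eqref{spray} in the coordinates $(t,y,z)$ shows that
\[G=G_0(t,y)+2uG_1(t,y)+u^2G_2(t,y).\]
As $r\le\delta^{2\epsilon}$ and $\alpha\ge\delta$, Taylor expansion of $H$ shows that each $G_i$ is a polynomial plus $\delta^{10}$ times a tame function.

\begin{lemma}\label{remez}
If a polynomial $P$ satisfies $|P(t,y(t),y'(t))|\le b$ at all incidences of a configuration, then $\|P\|\lea b$.
\end{lemma}

\begin{proof}
We may assume the configuration is regular. Write $P=\sum_kP_k(t,y)u^k$ and $b'=b+\kappa\|P\|$. The values of $y$ in a cell agree to within $\Delta\le\kappa$, so interpolation at separated slopes gives $P_k(t,y(t))=O^*(b')$ at every incidence. By \eqref{ode}, $y(t)$ is affine up to $O^*(r)$. Interpolation at separated times therefore extends the bound to all $t\in[0,1]$. Finally, take curves with separated slopes in one cell, at time $s$. For $|t-s|\ge1/4$ their values $y(t)$ are separated. Interpolating in $y$ and then in $t$ gives $\|P\|\lea b+\kappa\|P\|$, and the last term is absorbed.
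\end{proof}

\begin{lemma}\label{count}
Let $(\Gamma,I)$ be a configuration.

$\mathrm{(a)}$ $G$ is tame. Each $\gamma\in\Gamma$ has $|\gamma''|\lea1$ and is within $\delta^{10}$ of a polynomial curve in $C^2[0,1]$.

$\mathrm{(b)}$ For fixed $t$ and $\Delta\le\rho\le1$, the curves of $\Gamma$ with $(\gamma(t),\gamma'(t))$ in a given $\rho$-ball have mass $\lea K\rho^2$. In particular $\mu(\Gamma)\lea K$.
\end{lemma}

\begin{proof}
(a) The $j$-th derivative of $X(t)$ is $O(r^{j-1}/\theta)$, so Taylor's formula gives the approximation. Norms on polynomials of bounded degree are equivalent, so (C1) gives $|\gamma''|\lea1$. By \eqref{ode}, $G=O^*(1)$ at all incidences. Now apply Lemma \ref{remez} to the polynomial part of $G$.

(b) By (a) and \eqref{defect}, $|\nabla^2h|\lea K$. Hence for these curves $X(t)$ lies in an $O^*(\rho)$-ball, and $X'=(y',h_t+y'h_y+\alpha z')$ lies within $O^*(K\rho)$ of a segment of length $O^*(\rho)$. In the original coordinates the positions vary by $O^*(r\theta\rho)$, and the slopes lie within $O^*(K\theta\rho)$ of a segment of length $O^*(\theta\rho)$. The geodesic flow is Lipschitz, so the points $p_\gamma$ lie within $O^*(K\theta\rho)$ of a Lipschitz image of a $1\times O^*(\theta\rho)$ rectangle. They are $\delta$-separated and $K\theta\rho\ge\delta$. Their number is therefore $\lea K\theta^2\rho^2\delta^{-3}$.
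\end{proof}

The curvature hypothesis is used only in the following lemma.

\begin{lemma}\label{curv}
If a frame carries a configuration, then $\alpha\gea r^3\theta^2$.
\end{lemma}

\begin{proof}
We may assume $\alpha\le r$. Take components in the coordinates $(x_0,x_1,x_2)=(rt,r\theta X)$, in which the metric is uniformly smooth. The surface $S=\{z=0\}$ has the commuting tangent fields
\[e_1=\partial_{x_0}+\theta h_t\partial_{x_2},\qquad e_2=\partial_{x_1}+h_y\partial_{x_2}\]
and the defining function $\psi=r\theta\alpha z$. The fields $e_i$, the form $d\psi$ and the unit normal $n$ are tame functions of $(t,y)$, with $|e_1\wedge e_2|\gtrsim1$ and $|d\psi|\gtrsim1$. Up to tame terms of order zero, $\nabla_{e_1}=r^{-1}\partial_t$ and $\nabla_{e_2}=(r\theta)^{-1}\partial_y$.

A geodesic tangent to $S$ with velocity $V=e_1+\theta ue_2$ has $d\psi(V)=0$. Hence at the point of tangency
\[\nabla^2\psi(V,V)=\frac{d^2\psi}{dx_0^2}=\frac{\alpha\theta}{r}\,G(t,y,u).\]
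So $|d\psi|\langle\nabla_{e_i}n,e_j\rangle$ equals $\alpha\theta G_0/r$, $\alpha G_1/r$ and $\alpha G_2/(r\theta)$ for $(i,j)=(1,1),(1,2)$ and $(2,2)$. Thus $\nabla_{e_1}n$ is $\alpha/r$ times a tame field, and $\nabla_{e_2}n$ is $\alpha/(r\theta)$ times a tame field. It follows that
\[R(e_1,e_2)n=\nabla_{e_1}\nabla_{e_2}n-\nabla_{e_2}\nabla_{e_1}n\]
is $\alpha/(r^2\theta)$ times a tame field. For an orthonormal basis $E_1,E_2$ of $TS$ we have $\Ric(E_1,n)=\langle R(E_2,E_1)n,E_2\rangle$, and likewise with the indices exchanged. So the tangential part $Z$ of the vector $\Ric(n)$ is also $\alpha/(r^2\theta)$ times a tame field. For unit $v,w\in TS$,
\[(\nabla_v\Ric)(n,w)=\langle\nabla_vZ,w\rangle+\Ric(n,n)\langle\nabla_vn,w\rangle-\Ric(\nabla_vn,w).\]
We conclude that $D(n)\lea\alpha/(r^3\theta^2)$.

By (C1), some vector of $\V$ is based within $O^*(\alpha)$ of $S$ and makes an angle $O^*(\alpha)$ with $S$. There $n$ is within $o(1)$ of the compact set of unit vectors orthogonal to a member of $\V$. Hence $D(n)\gtrsim1$.
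\end{proof}

\subsection{Multiplicity argument}

\begin{lemma}\label{mult}
There are $r\in[\delta,\kappa^2]$, $\theta\in[\delta/r,1]$, $\lambda\le1$ and $N>0$, with $\lambda r\gtrsim\kappa^3\lambda_0$, such that both of the following hold.

$\mathrm I.$ $|E|\gea\kappa\lambda r^3N^{-1}\delta^3\#\Gamma_0$.

$\mathrm{II}.$ Either $N\lesssim\kappa^{-2}$, or a frame with these $r,\theta$ and with $\alpha=1$ carries a $(\lambda,N)$-configuration.
\end{lemma}

\begin{proof}
For each $\gamma$ choose a dyadic interval $J_\gamma$, of length in $[\delta,\kappa^2]$, maximizing $|J|^{-\epsilon}|Y^0_\gamma\cap J|$. The maximum is $\gtrsim\kappa^2\lambda_0$. By pigeonholing, keep $\approx\#\Gamma_0$ curves with $|J_\gamma|=r$ and $\lambda r\le|Y^0_\gamma\cap J_\gamma|<2\lambda r$. Then $\lambda r\gtrsim\kappa^3\lambda_0$, so $\lambda\ge\delta^2$. Let $I_0$ consist of the pairs $(\gamma,x_0)$ with $\gamma$ kept and $x_0\in Y^0_\gamma\cap J_\gamma$. If $\nu_0$ is $\delta^3$ times the product of counting measure and $dx_0$, then $\nu_0(I_0)\approx\lambda r\delta^3\#\Gamma_0$.

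For dyadic $\theta\in[\delta/r,1]$, put two curves in the same \emph{$\theta$-box} if they have the same $J_\gamma$ and, at its left endpoint, their positions share a dyadic $r\theta$-square and their slopes share a dyadic $\theta$-square. An \emph{old cell} is a set $\{x_0\}\times q$ with $q$ a dyadic $\delta$-square. For an element of $I_0$, let $m_\theta$ count the elements of $I_0$ with the same old cell and the same $\theta$-box, and choose $\theta$ maximizing $\theta^{-\epsilon}m_\theta$. Pigeonholing gives $I_1\subset I_0$, with $\nu_0(I_1)\approx\nu_0(I_0)$, on which $\theta$ is constant and $m\le m_\theta<2m$. Put $N=m\delta r^2$.

For a $\theta$-box $\mathcal B$, let $E_{\mathcal B}\subset E$ be the union of the old cells used by its elements of $I_1$. Then
\begin{equation}\label{boxes}
\nu_0(I_1)\lesssim m\delta\sum_{\mathcal B}|E_{\mathcal B}|\lesssim\nu_0(I_0).
\end{equation}
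An old cell meets $O(1)$ of the $1$-boxes, and $m_\theta\ge\theta^\epsilon m_1\ge\kappa m_1$ on $I_1$. So it lies in $O(\kappa^{-1})$ sets $E_{\mathcal B}$. This proves I.

The points $p_\gamma$ of one box lie in an $O(\theta)$-tube, so $m\lesssim\theta^2\delta^{-3}$. That is, $N\lesssim\Delta^{-2}$ with $\Delta=\delta/(r\theta)$. We may therefore assume $\Delta\le\kappa$. By \eqref{boxes}, some box $\mathcal B$ carries a part of $I_1$ of measure $\gea\lambda r\delta^3\#\mathcal B+m\delta|E_{\mathcal B}|$. Use a frame over its interval $J_\gamma$, with $\bar\gamma\in\mathcal B$, $h=0$ and $\alpha=1$. Dividing the last bound by $r\theta^2$ gives (C4). The definition of a box gives (C1), and the choice of $J_\gamma$ gives (C2).

It remains to choose $\Theta$. For $\Delta\le\rho\le1$, the curves in an old cell with $X'$ in a $\rho$-disc belong to $O(1)$ boxes of size comparable to $\theta\rho$. By the choice of $\theta$, those from $I_1$ have mass $\lesssim N\Delta^2\rho^\epsilon$. For an incidence and $e\in S^1$, form the sum
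\[\sum_{\tilde\gamma}\mu(\tilde\gamma)\big(|e\cdot(X_\gamma'-X_{\tilde\gamma}')|+\Delta\big)^{-\epsilon}\]
over the incidences of $\mathcal B$ in the same old cell. Since $\int_{S^1}(|e\cdot v|+\Delta)^{-\epsilon}de\lesssim(|v|+\Delta)^{-\epsilon}$, its mean in $e$ is $\lea N\Delta^2$. Hence for some $e$ the sum is $\lea N\Delta^2$ on half of the incidences. Keep these and take the $y$-axis along $e$. Each cell of the frame meets $O(1)$ old cells, so (C3) follows.
\end{proof}

\subsection{Auxiliary maximal function}

In this subsection the configuration lies close to the surface $z=0$:
\begin{equation}\label{flat}
\Delta\le\kappa^2,\qquad|z|+|z'|\lea\kappa\ \text{ on }[0,1]\text{ for all }\gamma\in\Gamma.
\end{equation}
Fix a dyadic interval $J$ of length $\sigma\in[\Delta,\Delta/\kappa]$. Suppose we are given sets $Y_\gamma\subset J$ and numbers $a\in\R$, $C_*>0$ such that
\begin{equation}\label{thin}
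|Y_\gamma\cap J'|\le C_*\Delta(|J'|/\Delta)^a\quad\text{for all dyadic }J'\text{ with }\Delta\le|J'|\le\sigma.
\end{equation}
Let $T_\gamma$ be the union of the cells visited by $\gamma$ at times in $Y_\gamma$. Fix $\gamma_*\in\Gamma$ and $\eta\approx1$. For $t\in J$ define
\[A(f)(t)=\max_\gamma\ \Delta^{-2}\int_{T_\gamma}|f|,\]
where $\gamma$ runs over the curves of $\Gamma$ that share a cell with $\gamma_*$ at time $t$ and satisfy $|y'(t)-y_*'(t)|\ge\eta$. If there are none, $A(f)(t)=0$.

\begin{theorem}\label{aux}
Under \eqref{flat} and \eqref{thin},
\[\int_{Y_{\gamma_*}}|A(f)|^2dt\lea C_*^2\Big(\frac\sigma\Delta\Big)^a\|f\|_2^2.\]
\end{theorem}

\begin{proof}
Linearize by choosing a curve $\gamma_t$ for each $t$. Let $\rho\in[\Delta,\sigma]$ be dyadic and comparable to $\max(|t-t'|,\Delta)$. We claim that the times in $J$ at which $\gamma_t$ and $\gamma_{t'}$ share a cell lie in an interval of length $\lea\sigma\Delta/\rho$.

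We may assume $\rho\ge L^C\Delta$ with $C$ large. Project onto the surface $z=0$, and let $d$ be the difference of the two $y$-coordinates. Transversality to $\gamma_*$ and \eqref{ode} give $|d(t')|\gtrsim\eta\rho$. If $|d|\le\Delta$ somewhere in $J$, then $b=\max_J|d'|$ satisfies $b\gtrsim\eta\rho/\sigma$, and hence $b\ge\Delta/\sigma\ge\kappa$. By \eqref{flat}, the positions and velocities of the two curves then differ by $O^*(b)$ on $J$. So \eqref{ode} gives $|d''|\lea rb$, and $|d'|\ge b/2$ throughout $J$. The claim follows.

By the claim and \eqref{thin}, the kernel of $AA^*$ satisfies
\[\Delta^{-4}|T_{\gamma_t}\cap T_{\gamma_{t'}}|\lea C_*\Delta^{-1}(\sigma/\rho)^a.\]
For fixed $t$, the $t'\in Y_{\gamma_*}$ giving a particular $\rho$ have measure $\lesssim C_*\Delta(\rho/\Delta)^a$. Summing over $\rho$ and applying Schur's test completes the proof.
\end{proof}

We use this estimate to magnify the $z$-direction.

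\begin{lemma}\label{magnify}
Let a $(\lambda,N)$-configuration satisfy \eqref{flat}, and put $c=\epsilon^{1/\epsilon}$. For some dyadic $\varrho\in[\kappa,\kappa^c]$, the frame obtained by replacing $\alpha$ with $\varrho\alpha$ carries a $(\tilde\lambda,\tilde N)$-configuration with
\begin{equation}\label{gain}
\tilde N\tilde\lambda\gea\varrho^{1+2\epsilon}N\lambda.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of scale.} Let $j_0=\log_2(1/\kappa)$. For an incidence $(\gamma,t)$ and $0\le j\le j_0$, let $J_j$ be the dyadic interval of length $2^j\Delta$ containing $t$, and put $F(j)=\log_2(|I_\gamma\cap J_j|/\Delta)$. Then $F$ is nondecreasing and $F(j)\le j$. Since $\lambda\ge\delta^2$, we may ignore incidences with $2^{F(0)}<\delta^3$. There is $j_1\in[cj_0,j_0]$ with
\[F(j)\le jF(j_1)/j_1+\epsilon j_1\qquad(0\le j\le j_1).\]
To see this, try $j_1=j_0$. If the inequality fails at $j$, then $F(j_1)>0$, $j>\epsilon j_1$ and $F(j)/j>F(j_1)/j_1+\epsilon$. Replace $j_1$ by $j$. As $F(j)/j\le1$, this happens at most $1/\epsilon$ times.

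Pigeonhole to get $I_1\subset I$, with $\nu(I_1)\approx\nu(I)$, on which $\sigma=2^{j_1}\Delta$ is constant and $\beta\sigma\le|I_\gamma\cap J_{j_1}|<2\beta\sigma$ for a fixed $\beta\le1$. Put $\varrho=\Delta/\sigma$. For every dyadic $\sigma$-interval $J$, the sets $Y_\gamma=(I_1)_\gamma\cap J$ satisfy \eqref{thin} with
\begin{equation}\label{param}
C_*=2\varrho^{-\epsilon},\qquad(\sigma/\Delta)^a=\beta\sigma/\Delta.
\end{equation}
Call $(\gamma,J)$ a \emph{piece} if this set is nonempty, and give it the mass $\mu(\gamma)$. The pieces have total mass at most $\nu(I)/(\beta\sigma)$. So, after shrinking $I_1$ by at most half, we may assume $|(I_1)_\gamma\cap J|\approx\beta\sigma$ for every piece.

\emph{Step 2: the new configuration.} A \emph{grain} is a dyadic $\sigma\times\sigma\times\Delta$ box in $(t,y,z)$. Assign each piece to the grain containing its starting point. Pigeonholing again, keep a family $\mathcal Q$ of grains, each of which receives mass comparable to one number $w$, with
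\[\nu(I)\approx\beta\sigma w\,\#\mathcal Q.\]
Over $J$, the $y$-coordinate of a curve changes by $O^*(\sigma)$, and its $z$-coordinate by $O^*(\kappa\sigma)=O^*(\Delta)$. Dilate the cross-section of $Q$ by $L^C$ to get $Q^*$. For large $C$, it contains all cells visited over $J$ by the pieces of $Q$ and by the curves that share a cell with them. The $Q^*$ have overlap $\lea1$, and $N|E(I)|\approx\nu(I)$. So at least half of the grains satisfy
\begin{equation}\label{grain}
N|E(I)\cap Q^*|\lea\beta\sigma w.
\end{equation}
Keep only these, and let $I_2\subset I_1$ be the part belonging to their pieces.

Let $\tilde I$ be the union of the sets $\{\gamma\}\times J$ over these pieces, and put
\[\tilde\lambda=\lambda/\beta,\qquad\tilde N=w/\sigma^2.\]
In the new frame $z$ is replaced by $z/\varrho$, cells have side $\sigma\le\kappa$, and grains become cubes. Condition (C1) follows from \eqref{flat}. Condition (C2) holds because $|\tilde I_\gamma\cap J'|\le\beta^{-1}|I_\gamma\cap3J'|$ for $|J'|\ge\kappa$. Condition (C4) holds because $\nu(\tilde I)\approx\sigma w\#\mathcal Q\approx\nu(I)/\beta$ and, in the new frame, $|E(\tilde I)|\lea\sigma^3\#\mathcal Q$.

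For (C3), note that a new cell receives pieces from $\lea1$ grains. If $|U|\ge\kappa$, a piece with $y'\in U$ at one time has $y'\in3U$ on all of $J$. By (C3) for $I$ and \eqref{grain}, such pieces in one grain have mass
\[\lea(\beta\sigma)^{-1}N|U|^\epsilon|E(I)\cap Q^*|\lea w|U|^\epsilon=\tilde N\sigma^2|U|^\epsilon.\]

\emph{Step 3: a lower bound for $w$.} Take a regular $I_3\subset I_2$ by Lemma \ref{refine}. Some piece $(\gamma_*,J)$, say in the grain $Q$, has $|(I_3)_{\gamma_*}\cap J|\gea\beta\sigma$. At each of these times, another piece shares a cell with $\gamma_*$ and has slope differing by at least $\eta$. Thus $A(f)(t)\gea\beta\sigma$ at these times, for $f=\chi_{E(I)\cap Q^*}$. Theorem \ref{aux} and \eqref{param} give
\[(\beta\sigma)^3\lea\varrho^{-2\epsilon}\frac{\beta\sigma}{\Delta}\,|E(I)\cap Q^*|.\]
With \eqref{grain} this yields $w\gea\varrho^{2\epsilon}N\beta\sigma\Delta$, which is \eqref{gain}.
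\end{proof}

{\bf Remark:} In variable curvature the auxiliary maximal function of \cite{sogge,xi} loses a power of $\delta$, as Sogge showed. We avoid this loss by using it only inside a grain, where the problem is again 2-dimensional.

\subsection{A key lemma}

We need the curved trilinear Kakeya inequality of Bourgain and Guth \cite[Theorem 6]{bg}. Let $\mathcal T$ be a finite family of $\Delta$-neighborhoods of algebraic arcs in the unit ball of $\R^3$, with bounded degree and $C^2$ norm. For $x\in T$, let $v_T(x)$ be the unit tangent of the arc at a point within $\Delta$ of $x$. Then
\begin{equation}\label{tri}
\int\Big(\sum_{T_1,T_2,T_3\in\mathcal T}\chi_{T_1}\chi_{T_2}\chi_{T_3}|v_{T_1}\wedge v_{T_2}\wedge v_{T_3}|\Big)^{1/2}\lesssim\Delta^3(\#\mathcal T)^{3/2}.
\end{equation}
The result is stated there in $\R^4$, with $\Delta^4$ on the right. Placing the arcs in a hyperplane gives \eqref{tri}.

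\begin{lemma}\label{key}
Let a frame with $\Delta\le\kappa^2$ carry a $(\lambda,N)$-configuration. Then either
\begin{equation}\label{good}
N\lambda\lea\kappa^{-1}K\Delta^{-2/3},
\end{equation}
or a frame with the same $r,\theta,\alpha$ carries a $(\lambda,N)$-configuration satisfying \eqref{flat}.
\end{lemma}

\begin{proof}
We may assume the configuration is regular. Moving an error into $rR_2$, we may also assume that $G$ in \eqref{ode} is a polynomial, quadratic in $u$, with $\|G\|\lea1$. Put
\[\tau=\max\Big(\frac{K}{N\lambda^2},\,\Delta\Big).\]
Then \eqref{good} follows from
\begin{equation}\label{enough}
N^2\Delta^2\lambda/K\lea K\tau\kappa^{-2}.
\end{equation}
Indeed, according to the value of $\tau$, this gives $(N\lambda)^3\lea\kappa^{-2}K^3\Delta^{-2}$ or $(N\lambda)^2\lea\kappa^{-2}K^2\Delta^{-1}$.

\emph{Step 1: bushes.} The solution of \eqref{ode} with position $(y_0,z_0)$ and velocity $(u,v)$ at time $s$, all of size $\lea1$, is
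\begin{equation}\label{model}
\begin{aligned}
y(t)&=y_0+u(t-s)+O^*(r),\\
z(t)&=z_0+v(t-s)+\int_s^t(t-\xi)\,G(\xi,y_0+u(\xi-s),u)\,d\xi+O^*(r).
\end{aligned}
\end{equation}
The errors remain $O^*(r)$ after two differentiations in $t$ and the data. This holds because \eqref{ode} and its variational equations are triangular apart from coefficients of size $O^*(r)$.

In particular, two cells at times at least $\eta$ apart determine the velocity up to $O^*(\Delta)$. By Lemma \ref{count}, the curves visiting both have mass $\lea K\Delta^2$. Now fix an occupied cell $\{s\}\times q$. Suppose that, on half of its curves, we mark a subset of $I_\gamma\setminus(s-\eta,s+\eta)$ of measure $\gea\lambda$. Then the union $\Omega$ of the cells containing marked incidences satisfies
\begin{equation}\label{bush}
|\Omega|\gea N\Delta^2\lambda/K.
\end{equation}
Since $N|\Omega|\lea\nu(I)\lea K$, this proves \eqref{enough} when $\tau>\kappa^2$. From now on $\tau\le\kappa^2$.

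\emph{Step 2: planes.} On each occupied cell let $\Xi$ be the mean of $|\det(V_1,V_2,V_3)|$ over triples from $\Gamma(t,q)$, where $V_i=(1,\gamma_i'(t))$. Apply \eqref{tri}, after a dilation by $L^{-C}$, to the polynomial curves of Lemma \ref{count}. The determinants change by $O^*(\Delta)$, so
\[\frac1{|E(I)|}\int_{E(I)}\Xi^{1/2}\lea\frac{\mu(\Gamma)^{3/2}}{N^{3/2}|E(I)|}+\Delta^{1/2}\lea\tau^{1/2}.\]
Here we used $N|E(I)|\approx\lambda\mu(\Gamma)$ and $\mu(\Gamma)\lea K$. Thus $\Xi\lea\tau$ on half of $E(I)$. In such a cell we can choose $\gamma_1,\gamma_2$ with $|y_1'-y_2'|\ge\eta$ so that the determinant is $\lea\tau$ for half of the $\gamma_3$. Keep these incidences and regularize, adjusting $\eta$. Each occupied cell now has numbers $a,k=O^*(1)$ such that
\begin{equation}\label{plane}
z'(t)=a+ky'(t)+O^*(\tau)\qquad\text{for all }\gamma\in\Gamma(t,q).
\end{equation}
Write $k_\gamma(t)$ for the number $k$ in the cell of the incidence $(\gamma,t)$.

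\emph{Step 3: twisting.} Fix an occupied cell at time $s$, with center $(y_0,z_0)$ and numbers $a,k$. Consider the geodesics from its center with velocities $(u,a+ku)$, $|u|\le L^C$. By \eqref{model}, for $|t-s|\ge\eta$ they sweep out a graph $z=\varphi(t,y)$ with $\|\varphi\|_{C^2}\lea1$. For large $C$, its domain includes all values of $y$ taken by $\Gamma$. By \eqref{plane}, each $\gamma\in\Gamma(s,q)$ is within $O^*(\tau)$, in $C^1$, of a geodesic on this graph. Computing $\partial_uz/\partial_uy$ from \eqref{model}, we find that along $\gamma$
\begin{equation}\label{transport}
\begin{gathered}
\varphi_y(t,y(t))=k_\gamma(s)+B_\gamma(s,t)+O^*(\kappa^2),\\
B_\gamma(s,t):=\frac1{t-s}\int_s^t(t-\xi)\big[(\xi-s)G_y+G_u\big]d\xi.
\end{gathered}
\end{equation}
In this and the following integrals, functions are evaluated at $(\xi,l_\gamma(\xi),l_\gamma')$, where $l_\gamma(\xi)=y(0)+\xi y'(0)$. For distinct $s,t\in I_\gamma$ put
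\[\omega_\gamma(s,t)=k_\gamma(t)-k_\gamma(s)-B_\gamma(s,t).\]
Call $(\gamma,s)$ \emph{twisted} if at least a tenth of the $t\in I_\gamma$ satisfy $|t-s|\ge\eta$ and $|\omega_\gamma(s,t)|\ge\kappa$.

Suppose that in some occupied cell half of the incidences are twisted. Mark the corresponding times $t$, and let $\Omega$ and $\varphi$ be as above. A cell of $\Omega$ contains a marked incidence $(\gamma_1,t)$. It also contains curves $\gamma_2$, of total mass $\approx N\Delta^2$, with $|y_2'(t)-y_1'(t)|\ge\eta$. For such a curve let $\zeta=z_2-\varphi(\cdot,y_2)$. Then $\zeta(t)=O^*(\tau)$. Since $z_1'-\varphi_t-\varphi_yy_1'=O^*(\tau)$, \eqref{plane} and \eqref{transport} give
\[\zeta'(t)=\omega_{\gamma_1}(s,t)\,(y_2'(t)-y_1'(t))+O^*(\kappa^2),\qquad\text{so}\qquad|\zeta'(t)|\gea\kappa.\]
These incidences $(\gamma_2,t)$ have measure $\gea N|\Omega|$.

On the other hand, $|\zeta''|\lea1$ for each $\gamma_2\in\Gamma$. Cut $\{|t-s|\ge\eta\}$ into $\lea\kappa^{-1}$ intervals of length at most $L^{-C}\kappa$. If one of them contains a time as above, then $|\zeta'|\gea\kappa$ on all of it, so $|\zeta|\lea\tau$ only on a length $\lea\tau/\kappa$. Therefore $N|\Omega|\lea\mu(\Gamma)\tau\kappa^{-2}$. Together with \eqref{bush}, this proves \eqref{enough}.

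\emph{Step 4: no twisting.} In the remaining case the untwisted incidences have measure at least $\nu(I)/2$, so they contain a regular configuration $I'$. If $s_1,s_2\in I'_\gamma$, then $|\omega_\gamma(s_1,t)|$ and $|\omega_\gamma(s_2,t)|$ are both less than $\kappa$ for at least three fifths of the $t\in I_\gamma$. For these $t$,
\begin{equation}\label{agree}
k_\gamma(s_1)+B_\gamma(s_1,t)=k_\gamma(s_2)+B_\gamma(s_2,t)+O(\kappa).
\end{equation}
Introduce the polynomial
\[W=G_y-\tfrac12(G_{ut}+uG_{uy})=(\partial_yG_0-\partial_tG_1)+u(\partial_yG_1-\partial_tG_2).\]
Integration by parts gives
\begin{equation}\label{parts}
\begin{gathered}
B_\gamma(s,t)=\frac12\int_s^tG_u\,d\xi+\mathcal S_sW(t),\\
\mathcal S_sW(t):=\frac1{t-s}\int_s^t(t-\xi)(\xi-s)W\,d\xi.
\end{gathered}
\end{equation}
Choose $s_1,s_2\in I'_\gamma$ with $|s_1-s_2|\approx1$. By \eqref{agree} and interpolation, all nonconstant coefficients of the polynomial $\mathcal S_{s_1}W-\mathcal S_{s_2}W$ are $O^*(\kappa)$. A direct computation gives
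\[\mathcal S_s(\xi^j)(t)=\frac{t^{j+2}}{(j+2)(j+3)}-\frac{2s\,t^{j+1}}{(j+1)(j+2)(j+3)}+\text{lower powers of }t.\]
So $(\mathcal S_{s_1}-\mathcal S_{s_2})\xi^j$ has degree $j+1$, with leading coefficient of size $\approx1$. Solving this triangular system shows that $W=O^*(\kappa)$ along $l_\gamma$, and hence along $\gamma$. By Lemma \ref{remez}, $\|W\|\lea\kappa$.

By the Poincar\'e lemma, applied twice, the kernel of the linear map $G\mapsto W$ consists of polynomials $\mathcal Dh_1$. The degrees are bounded, so there is a polynomial $h_1(t,y)$ with
\[\|h_1\|\lea1,\qquad\|G-\mathcal Dh_1\|\lea\kappa.\]
This has two consequences. First, $(z-h_1(t,y))''=O^*(\kappa)$ along every curve. Second, \eqref{parts} gives $B_\gamma(s,t)=\partial_yh_1(t,y(t))-\partial_yh_1(s,y(s))+O^*(\kappa)$. So by \eqref{agree},
\begin{equation}\label{const}
k_\gamma(s)-\partial_yh_1(s,y(s))\ \text{ varies by }O^*(\kappa)\text{ as }s\text{ ranges over }I'_\gamma.
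\end{equation}

To each occupied cell of $I'$ attach the affine function $\Lambda(t,y)$ for which $h_1+\Lambda$ has value $z_0$ and gradient $(a,k)$ at $(s,y_0)$. By \eqref{plane} and the first consequence, every curve of that cell satisfies
\begin{equation}\label{inslab}
\|z-(h_1+\Lambda)(t,y)\|_{C^1[0,1]}\lea\kappa.
\end{equation}
Suppose two cells share a curve of $I'$. By \eqref{const}, the $y$-coefficients of their functions $\Lambda$ differ by $O^*(\kappa)$. By \eqref{inslab}, so do the other two coefficients. Partition the cells according to the dyadic $\kappa$-cube containing the coefficients of $\Lambda$. Each curve occurs in $\lea1$ parts, so one part is a configuration, by Lemma \ref{refine}(b). All its curves satisfy \eqref{inslab} with a single $\Lambda$.

Finally, replace $h$ by $h+\alpha(h_1+\Lambda)$. In each time slice this change of coordinates preserves $y$ and area, and is $O^*(1)$-bi-Lipschitz. So (C1)--(C4) persist, and \eqref{inslab} becomes \eqref{flat}.
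\end{proof}

{\bf Remark:} Step 4 uses that $G$ is quadratic in $u$, which is a feature of geodesics. For $G=u^3$ one also has $G_y-\frac12(G_{ut}+uG_{uy})=0$, but no $h_1$ exists.

\subsection{Completion of the proof}

Take $r,\theta,\lambda,N$ from Lemma \ref{mult}. We claim that
\begin{equation}\label{final}
N\lambda\lea\kappa^{-6}(r/\delta)^{2/3}.
\end{equation}
This is clear if $N\lesssim\kappa^{-2}$. Otherwise we have a configuration with $\alpha=1$. As long as $\Delta\le\kappa^2$ and Lemma \ref{key} gives its second alternative, apply Lemma \ref{magnify}. Each round multiplies $\Delta$ by at least $\kappa^{-c}$, so the process stops after at most $1/(c\epsilon)$ rounds.

We end with a $(\tilde\lambda,\tilde N)$-configuration in a frame with parameters $r,\theta,\alpha$. By \eqref{gain} and $\alpha\ge\delta$,
\[\tilde N\tilde\lambda\gea\alpha^{1+2\epsilon}N\lambda\ge\kappa^2\alpha N\lambda.\]
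Either \eqref{good} holds for this configuration, or $\Delta>\kappa^2$. In the second case we use $\tilde N\Delta^2\lea\mu(\Gamma)\lea K$, which follows from Lemmas \ref{refine} and \ref{count}. In both cases $\tilde N\tilde\lambda\lea\kappa^{-4}K\Delta^{-2/3}$. Hence
\[N\lambda\lea\kappa^{-6}\,\frac{\alpha+r}{\alpha}\Big(\frac{r\theta\alpha}{\delta}\Big)^{2/3}\le\kappa^{-6}\Big(\frac r\delta\Big)^{2/3}\Big[1+\Big(\frac{r^3\theta^2}{\alpha}\Big)^{1/3}\Big].\]
By Lemma \ref{curv} the bracket is $\lea1$, which proves \eqref{final}.

Inserting \eqref{final} in part I of Lemma \ref{mult} gives
\[|E|\gea\kappa^7\lambda^2r^{7/3}\delta^{2/3}\cdot\delta^3\#\Gamma_0.\]
Since $\lambda\le1$ and $\lambda r\gtrsim\kappa^3\lambda_0$, we obtain \eqref{goal}. As $\epsilon$ is arbitrary, Theorem \ref{thmA} follows.\qed

\section{Nikodym maximal function for generic metrics}

From now on $\V$ is the whole unit tangent bundle. We show that a generic metric satisfies the hypothesis of Theorem \ref{thmA}, and that it also admits a focusing example of the kind found in \cite{ms,sogge}.

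\subsection{Preliminaries}

\begin{lemma}\label{generic}
The metrics with both of the following properties form an open dense set.

$\mathrm{(a)}$ $D(n)>0$ for every unit vector $n$.

$\mathrm{(b)}$ At some point there is an orthonormal basis $e_1,e_2,e_3$ such that $e_3$ is an eigenvector of $\Ric$ with simple eigenvalue and $(\nabla_{e_1}\Ric)(e_3,e_2)\ne0$.
\end{lemma}

\begin{proof}
Property (a) is open by compactness. Property (b) is open because a simple eigenvector depends continuously on the metric.

For density, use normal coordinates at a point $o$. If $\dot g$ is homogeneous of degree $j\ge2$ near $o$, then the variation of $\Ric_{ab}$ is
\[\frac12\sum_c\big(\partial_c\partial_a\dot g_{cb}+\partial_c\partial_b\dot g_{ca}-\partial_c^2\dot g_{ab}-\partial_a\partial_b\dot g_{cc}\big)+O(|x|^{j-1}).\]
Take $\dot g=x_3P(x_1,x_2)\,dx_1^2+x_3Q(x_1,x_2)\,dx_2^2$. The leading variations of $\Ric_{31}$ and $\Ric_{32}$ are $-\frac12\partial_1Q$ and $-\frac12\partial_2P$. Linear $P,Q$ thus change the two numbers $\Ric_{3j}(o)$, $j\le2$, arbitrarily. Homogeneous quadratic $P,Q$ leave $\Ric(o)$ fixed and change the four numbers $\nabla_i\Ric_{3j}(o)$, $i,j\le2$, arbitrarily.

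These six numbers define a section of a rank 6 bundle over the compact 5-manifold of cooriented tangent planes, and its zeros are those of $D$. By the computation above and compactness, $g$ lies in a finite-dimensional family of metrics for which the total section is transverse to zero. Its zero set has dimension one less than the parameter space, and so projects to a null set. Hence (a) is dense.

For (b), take $\dot g=\phi g$ with $\phi$ homogeneous quadratic near $o$. This changes $\Ric(o)$ by $-\frac12(\nabla^2\phi+(\operatorname{tr}\nabla^2\phi)g)$, which is an arbitrary symmetric form. So we can make the eigenvalues at $o$ distinct. In an eigenbasis, a quadratic $P$ as above then makes $\nabla_1\Ric_{32}(o)\ne0$.
\end{proof}

\subsection{Completion of the proof}

Let $g$ be as in Lemma \ref{generic}. Theorem \ref{thmA} gives \eqref{main} for $p\le7/3$. The converse comes from the following lower bound.

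\begin{lemma}\label{example}
If $\mathrm{(b)}$ holds, then $f\mapsto f^{**}_\delta$ has norm $\gtrsim\delta^{(p-5)/(4p)}$ on $L^p$.
\end{lemma}

\begin{proof}
Use normal coordinates with axes $e_1,e_2,e_3$, and put $r=\delta^{1/4}$. At the origin, each curvature component with exactly one index equal to $3$ is $0$, $\pm\Ric_{31}$ or $\pm\Ric_{32}$, and so vanishes. The Christoffel symbols therefore satisfy $\mathsf C^3_{ij}=O(|x|^2+|x_3|)$ for $i,j\le2$, and all of them are $O(|x|)$.

Let $\gamma_{a,b}(s)$ be the geodesic with initial position $(0,a,0)$ and velocity $(1,b,0)$. If $|a|\le r$, $|b|\le1$ and $0\le s\le r$, then along it
\[x_3''=O(r^2+|x_3|+r|x_3'|),\qquad x_3(0)=x_3'(0)=0.\]
Hence $x_3=O(r^4)$. Let $f$ be the characteristic function of $\{|x|\le Cr,\ |x_3|\le C\delta\}$, with $C$ large. Then $\|f\|_p^p\lesssim r^6$, while $f^{**}_\delta\gtrsim r$ at all points $\gamma_{a,b}(s)$ with $|a|\le r$, $|b|\le1$ and $0\le s\le\ell/2$.

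We check that these points fill a set of measure $\gtrsim r$. At $a=b=0$, the derivatives of $\gamma_{a,b}$ in $a$ and $b$ are normal Jacobi fields $J_1,J_2$, with initial data $(e_2,0)$ and $(0,e_2)$. In the parallel frame extending $e_2,e_3$, the off-diagonal entry of the Jacobi operator is $\Ric(e_2,e_3)=c_0s+O(s^2)$, where $c_0\ne0$ by (b). Thus
\[J_1=\Big(1+O(s^2),\,-\frac{c_0s^3}6+O(s^4)\Big),\qquad J_2=\Big(s+O(s^3),\,-\frac{c_0s^4}{12}+O(s^5)\Big),\]
and $\det(J_1,J_2)=c_0s^4/12+O(s^5)$. So $(a,b,s)\mapsto\gamma_{a,b}(s)$ is a diffeomorphism near $(0,0,s_0)$ for a small fixed $s_0>0$. The part with $|a|\le r$ has image of measure $\gtrsim r$. We conclude that
\[\|f^{**}_\delta\|_p^p\,/\,\|f\|_p^p\gtrsim r^{p+1-6}=\delta^{(p-5)/4}.\qedhere\]
\end{proof}

By Lemma \ref{example}, \eqref{main} forces $(p-5)/4\ge p-3$, that is, $p\le7/3$. This proves Theorem \ref{thmB}.\qed

\end{document}
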